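\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\Proof}{\noindent Proof. }

\begin{document}

\title{Mordell--Weil groups of abelian varieties\\ over solvable extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

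Let $A$ be an abelian variety over a number field $K$, and $G$ a finite solvable group. We construct Galois extensions $L/K$ with group $G$ for which $(A(L)/A(K))\otimes\C$ is multiplicity free over $\End_K(A)[G]$ and has only constituents of real type (Theorem \ref{Main}). These are the only constituents which a root number can force. No hypothesis is made on the rank of $A$, on its endomorphisms, on the Galois action on its torsion points, or on the primes dividing $\#G$. In particular, if the center of $\End_K(A)\otimes\Q$ is a product of CM fields, every finite solvable group is the Galois group of an extension over which $A$ has no new point.

\section{Introduction}

\subsection{Diophantine stability}

An abelian variety $A$ over a number field $K$ is called diophantine stable in $L/K$ if $A(L)=A(K)$. The basic existence theorem is the following.

\begin{Theorem} {\rm (Mazur and Rubin \cite{MR2} Theorem 1.2)}
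Suppose that $A$ is simple and that all its endomorphisms are defined over $K$. Then for $\ell$ in a set of primes of positive density and for every $n\geq1$, $A$ is diophantine stable in infinitely many cyclic extensions of degree $\ell^n$.
\end{Theorem}

Fischer and Nordentoft \cite{FN}, building on Kriz and Nordentoft \cite{KN}, proved that the rank of a modular abelian variety over $\Q$ of analytic rank zero stays zero in infinitely many $G$-extensions, when $G$ is abelian and all prime factors of $\#G$ are large. The condition on $\#G$ is not needed for a product of two elliptic curves without rational isogenies. Pathak and Ray \cite{PR1}, \cite{PR2} treated certain metabelian groups and $\ell$-groups, for elliptic curves whose relevant Selmer group vanishes. Smith \cite{Sm1} determined the distribution of Selmer coranks in twist families under conditions on the residual representation. In \cite{Sm2} he removed these conditions for quadratic twists of elliptic curves over $\Q$; some curves over number fields, among them those with complex multiplication over the base field, are left open there.

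One cannot expect stability for every $A$ and $G$, because root numbers may force the rank to grow (see \S\ref{secremark}). The minimalist philosophy (see \cite{CD} \S4) predicts that nothing else forces it. This leads to the following problem.

\begin{Question}\label{Ques}
Given $A/K$ and a finite group $G$, is there a $G$-extension $L/K$ such that $(A(L)/A(K))\otimes\C$ contains only representations of the type that a root number can force, each at most once?
\end{Question}

For $A=0$ this is the inverse Galois problem, which Shafarevich solved for solvable groups. We answer Question \ref{Ques} affirmatively for all $A$ and all solvable $G$.

\subsection{Main Results}

Let $\psi$ be a simple $\End_K(A)\otimes\C$-module and $\rho$ an irreducible complex representation of $G=\Gal(L/K)$. We put $\epsilon(\psi,\rho)=1$ if $\psi\otimes\rho$ is the complexification of an $(\End_K(A)\otimes\R)[G]$-module, and $\epsilon(\psi,\rho)=0$ otherwise. We write $m(\psi,\rho)$ for the multiplicity of $\psi\otimes\rho$ in $A(L)\otimes\C$. For each prime $p$ we fix an isomorphism $\C\simeq\overline{\Q}_p$, and write $m_p(\psi,\rho)$ for the multiplicity in the Selmer group $H^1_f(L,V_p(A))\otimes\overline{\Q}_p$. By Kummer theory $m(\psi,\rho)\leq m_p(\psi,\rho)$.

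\begin{Theorem}\label{Main}
Let $A$ be an abelian variety over a number field $K$, and $G$ a finite solvable group. Let $\Sigma$ be a finite set of places of $K$, and $K'/K$ a finite extension. Then there is a Galois extension $L/K$ with group $G$ which has the following properties.\\
{\rm (1)} $L$ is linearly disjoint from $K'$, and every place in $\Sigma$ splits completely in $L$.\\
{\rm (2)} For every irreducible representation $\rho\neq1$ of $G$ there is a prime $p$ dividing $\#G$ such that
$$m(\psi,\rho)\leq m_p(\psi,\rho)\leq\epsilon(\psi,\rho)\quad\mbox{for all }\psi.$$
\end{Theorem}

By (1) there are infinitely many such fields when $G\neq1$. Since $A$ need not be simple, the theorem applies to finitely many abelian varieties at once.

\begin{Corollary}\label{Cor1}
{\rm (1)} Suppose that the center of $\End_K(A)\otimes\Q$ is a product of CM fields. Then for every finite solvable group $G\neq1$, there are infinitely many $G$-extensions $L/K$ with $A(L)=A(K)$.\\
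{\rm (2)} For arbitrary $A$, the same conclusion holds if $\#G$ is odd.\\
{\rm (3)} For arbitrary $A$ and every $n\geq3$, infinitely many characters of $G_K$ of order $n$ do not occur in $A(\overline K)\otimes\C$.
\end{Corollary}

\begin{Corollary}\label{Cor2}
Let $E/K$ be an elliptic curve with $\End_K(E)=\Z$ and root number $w$. Take $L$ as in Theorem \ref{Main}, with $\Sigma$ containing the bad and the infinite places.\\
{\rm (1)} $(E(L)/E(K))\otimes\C$ is a sum of distinct irreducible orthogonal representations.\\
{\rm (2)} Assume the parity conjecture for the Artin twists of $E$. If $w=1$, this sum is zero. If $w=-1$, it consists exactly of the orthogonal $\rho\neq1$ of odd dimension.\\
{\rm (3)} Suppose that $K$ is totally real, that $w=1$, and that every irreducible orthogonal character of $G$ is a $\Z$-linear combination of permutation characters. Then the sum is zero unconditionally.
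\end{Corollary}

We describe the proof. We build $L$ in layers with elementary abelian Galois group, and at each layer we choose the extension which minimizes the sum of the Selmer ranks. To see that the minimum is as small as claimed, we twist the layer by cocycles ramified at certain sets of $p$ primes, which we call blocks (\S\ref{secblocks}). Modulo a fixed power of $p$, the Selmer group of the twist is governed by a polynomial of bounded degree in the set of blocks (\S\ref{secpoly}). Given $m$ twists, we choose one more. This requires $O(m^{k-1})$ polynomial conditions, while we can prescribe about $m^k$ independent values of a Cassels--Tate pairing. So one of these values can be made non-zero (\S\ref{seckey}), and the rank drops.

The prime $2$ needs a further idea. A representation which is not symplectic may be symplectic modulo a power of $2$, and then the leading term of the pairing vanishes identically. We recover it by gluing the representation to an auxiliary module with a skew-symmetric form (\S\ref{sectwo}).

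Several ingredients are due to others. The comparison of Cassels--Tate pairings over a cube of twists by means of iterated commutators is Smith's \cite{Sm1}, and the passage to $V\oplus V^*(1)$ appears in \cite{Sm2}. Congruences between twists of $p$-power order are used to propagate non-vanishing in \cite{KN}. Taking the coefficient of $t_1\cdots t_k$ modulo the squares of the variables is Kolyvagin's derivative \cite{Ko}, in the form used by Kurihara \cite{Ku}. Our local conditions are variants of the transverse conditions of \cite{MR1}. The use of several primes with the same self-linking follows Khare, Larsen and Ramakrishna \cite{KLR}. In \S\ref{secsolv} we use Shafarevich's shrinking method (\cite{NSW} IX \S6), and prove the form of it that we need.

\begin{Remark}
\begin{rm}
We prove existence only, and obtain no density. The Selmer bound is proved for one prime $p$, which depends on $\rho$. When $\epsilon(\psi,\rho)=1$, we do not decide in general between the multiplicities $0$ and $1$.
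\end{rm}
\end{Remark}

\section{Selmer groups and auxiliary primes}

\subsection{Selmer groups of Artin twists}

We fix a prime $p$. Let $K_A$ be the field of definition of all endomorphisms of $A$. By Faltings \cite{Fa} we have $V_p(A)\otimes\overline{\Q}_p=\bigoplus_\psi\psi\otimes W_\psi$, where the $W_\psi$ are irreducible and pairwise non-isomorphic representations of $G_K$. Put $V=W_\psi\otimes\rho^\vee$. Then $m_p(\psi,\rho)=\dim H^1_f(K,V)$, where $H^1_f$ is the Selmer group of Bloch and Kato \cite{BK}. Since $V$ is a summand of the Tate module of an abelian variety, $H^0(K_v,V)=H^1(K_v,V)=0$ for finite $v\nmid p$.

\begin{Lemma}\label{LemV}
Suppose that the field $L$ cut out by $\rho$ is linearly disjoint from $K_A$.\\
{\rm (1)} $V$ is irreducible, and $V^*(1)\simeq W_{\bar\psi}\otimes\bar\rho^{\vee}$. There is a non-zero alternating equivariant pairing $V\times V\to\overline{\Q}_p(1)$ if and only if $\epsilon(\psi,\rho)=1$.\\
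{\rm (2)} $\dim H^1_f(K,V)=\dim H^1_f(K,V^*(1))$.
\end{Lemma}

\Proof (1) We have $\End_L(A)=\End_K(A)$, so the $W_\psi$ remain irreducible and distinct on $G_L$. Hence $V$ is irreducible, and a pairing on $V$ is the product of a pairing on $W_\psi$ and one on $\rho^\vee$. The Weil pairing is alternating and the Rosati involution is positive. Therefore $W_\psi^*(1)\simeq W_{\bar\psi}$, and $W_\psi$ is symplectic if $\psi$ is real and orthogonal if $\psi$ is quaternionic. So $V$ is symplectic exactly when $\psi$ and $\rho$ are both real or both quaternionic.

(2) Let $B$ be the Weil restriction of $A$ from $L$ to $\Q$. By the Euler characteristic formula for $H^1_f$ (\cite{FP} II 2.2), the difference of the two dimensions is the difference of the multiplicities of $\psi\otimes\rho$ in ${\rm Lie}(B)$ and in $H_1(B(\C),\Q)^+$. These two modules become isomorphic over $\R$.

\subsection{Global duality}

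For a finite set $S$ of places containing those above $p$ and $\infty$, let $K_S$ be the maximal extension of $K$ unramified outside $S$, and $G_S=\Gal(K_S/K)$. For each place $v$ we choose a decomposition group $D_v\subset G_K$; it is topologically finitely generated. We fix a primitive $p$-th root of unity $\zeta$. For a prime $q$ with ${\rm N}q\equiv1\pmod{p^2}$, we denote by $\sigma_q\in D_q$ a Frobenius element, and by $\tau_q$ an element of inertia which multiplies a $p$-th root of a uniformizer by $\zeta$. When we choose $q$ by the Chebotarev density theorem, the choice includes $D_q$ and $\sigma_q$.

For a finite module $M$ of $p$-power order, $M^*$ denotes the Cartier dual. If $pM=0$ and $D_q$ acts trivially, the local pairing is
\begin{equation}\label{local}
\langle z,y\rangle_q=\langle z(\tau_q),y(\sigma_q)\rangle-\langle z(\sigma_q),y(\tau_q)\rangle
\end{equation}
up to a sign independent of $q$. At a prime not above $p$, the unramified classes of $M$ and of $M^*$ are exact annihilators of each other.

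We use the following parts of Poitou--Tate duality (\cite{NSW} VIII \S6). The groups $\Sha^2(M)$ and $\Sha^1(M^*)$ of locally trivial classes are dual, both for $G_S$ and for $G_K$. A class in $H^3(G_S,M)$ which is trivial at the real places is zero. Finally, let subgroups ${\cal L}_v\subset H^1(K_v,M)$ and classes $z_v$ be given for $v\in S$. Then some class in $H^1(G_S,M)$ lies in every $z_v+{\cal L}_v$ if and only if $\sum_v\langle z_v,y\rangle_v=0$ for all $y\in H^1(G_S,M^*)$ which annihilate every ${\cal L}_v$.

\begin{Lemma}\label{LemEx}
Let $M$ be a finite $G_S$-module of $p$-power order, and $q_0\in S$ a prime not above $p$. Suppose that inertia at $q_0$ acts on $M$ through its pro-$p$ quotient, and let $\tau_0$ be a generator of this quotient. Let $q\notin S$ be a prime whose norm is $1$ modulo $p^2$ and modulo the exponent of $M$. Assume that $y(\sigma_q)=0$ for all $y\in Z^1(G_S,M^*)$ with $y(\tau_0)=0$.

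Then for every $b\in M$ fixed by $\sigma_q$, there is $z\in Z^1(G_{S\cup\{q\}},M)$ with $z(\tau_q)=b$ and $z(\tau_0)=0$, whose class is trivial at all places in $S\setminus\{q_0\}$.
\end{Lemma}

\Proof Let ${\cal L}_v$ be the unramified subgroup for $v=q_0,q$, and zero otherwise. Prescribe at $q$ a class with value $b$ at $\tau_q$, and zero elsewhere. A dual class which annihilates all ${\cal L}_v$ is represented by a cocycle $y$ on $G_S$ with $y(\tau_0)=0$, so it is trivial at $q$. Hence the required class exists. It is unramified at $q_0$, so it has a representative which vanishes at $\tau_0$.

\medskip

There are only finitely many cocycles $y$. So the assumption holds whenever $\sigma_q=\tau_0$ on a sufficiently large finite extension inside $K_S$.

\subsection{Blocks}\label{secblocks}

Let $F\subset K_S$ be a finite Galois extension of $K$ containing $\mu_{p^2}$. Put $\Gamma=\Gal(F/K)$ and $\Lambda=\Fp[\Gamma]$. Let $S^\circ\subset S$ be a set of primes which are unramified in $F$ and not above $p$. For a prime $q\notin S$ split completely in $F$, we call $z_q\in Z^1(G_{S\cup\{q\}},\Lambda)$ {\it standard} for $(S,S^\circ)$ if $z_q(\tau_q)=1$, if $z_q$ is unramified at $S^\circ$, and if its class is trivial at $S\setminus S^\circ$.

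We have no control on the value $z_q(\sigma_q)$. The next lemma allows us to cancel it.

\begin{Lemma}\label{LemBlock}
Let $\Omega\subset K_S$ be a finite Galois extension of $K$ containing $F$, and let $g_1,\dots,g_n\in\Gal(\Omega/F)$ with $n=p\kappa\,\#\Lambda$. Suppose that to every $q\notin S$ such that $\sigma_q|_\Omega$ is one of the $g_j$, we have attached a standard cocycle $z_q$ and one of $\kappa$ colors. Then there are a set $Q$ of $p$ such primes, of the same color and belonging to distinct indices $j$, and an element $s\in\Lambda$, such that
$$z_q(\sigma_{q'})=s\quad\mbox{for all }q,q'\in Q.$$
\end{Lemma}

We call $Q$ a {\it block}. The cocycle $\eta=\sum_{q\in Q}z_q$ satisfies $\eta(\tau_q)=1$ and $\eta(\sigma_q)=0$ for $q\in Q$.

\medskip

\Proof We choose $q_1,\dots,q_n$ successively so that $\sigma_{q_j}|_\Omega=g_j$ and
$$z_{q_i}(\sigma_{q_j})=z_{q_i}(\sigma_{q_i})\quad(i<j).$$
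This is possible by the Chebotarev density theorem. In fact, the conjugates of the $\tau_{q_i}$ lie in $G_\Omega$, so $(z_{q_i})_{i<j}$ maps $G_\Omega$ onto $\Lambda^{j-1}$. Among these primes we can find $p$ with the same color and the same value $s=z_q(\sigma_q)$.

Fix a perfect equivariant pairing $\Lambda\times\Lambda\to\mu_p$. For $\gamma\in\Gamma$, the reciprocity law for $z_q\cup z_{q'}\gamma$ and (\ref{local}) give
$$\langle1,z_{q'}(\sigma_q)\gamma\rangle=\langle z_q(\sigma_{q'}),\gamma\rangle .$$
This holds also for $q=q'$, so $\langle1,s\gamma\rangle=\langle s,\gamma\rangle$. If $q$ was chosen before $q'$, then $z_q(\sigma_{q'})=s$, and the two equations imply $z_{q'}(\sigma_q)=s$.

\subsection{Functions of bounded degree}

Let $f$ be a function on the subsets of $\{1,\dots,n\}$ with values in an abelian group. Put $\Delta_If=\sum_{J\subset I}(-1)^{\#(I\setminus J)}f(J)$, so that $f(I)=\sum_{J\subset I}\Delta_Jf$. We say that $f$ has degree $\leq d$ if $\Delta_If=0$ for $\#I>d$. This means that $f$ is a polynomial of degree $\leq d$ in the indicator variables of $I$. We need the following known variant of the Chevalley--Warning theorem (cf. \cite{Br}).

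\begin{Lemma}\label{LemCW}
Suppose that $f$ has degree $\leq d$ and takes values in a group killed by $p^a$ and generated by $r$ elements. If $n>drp^a$, then $f(I)=f(\emptyset)$ for some $I\neq\emptyset$.
\end{Lemma}

\Proof Embed the group in $(\Z/p^a)^r$, and lift the coordinates of $f-f(\emptyset)$ to integral polynomials $f_j$ of degree $\leq d$. The function $P=\prod_j\binom{f_j-1}{p^a-1}$ is prime to $p$ exactly where $f=f(\emptyset)$. Its degree is less than $n$, so its alternating sum over all subsets is zero. Hence $\emptyset$ is not the only such subset.

\section{Twists by blocks}

\subsection{Some definitions}\label{secdef}

Let $O$ be the ring of integers of a finite extension of $\Q_p(\zeta)$, with uniformizer $\varpi$. Put $\pi=\zeta-1$ and $O_N=O/\pi^N$. A bar denotes reduction modulo $\pi$. We fix a prime $q_0\nmid p$ and $\tau_0$ as in Lemma \ref{LemEx}. We also fix a finite $\Fp[G_K]$-module $C$, unramified at $q_0$ and generated by an element $c$.

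A {\it module of level $N$} is a free $O_N$-module $T$ of finite rank, with a finitely ramified action of $G_K$ and a decomposition $T=\bigoplus_\theta T_\theta$ indexed by the characters $\theta:C\to O^\times$, such that $gT_\theta=T_{g\theta}$. We let $C$ act on $T_\theta$ by $\theta$. We require that inertia at $q_0$ act through its pro-$p$ quotient, and that {\it $\tau_0$ act as $c$}. We denote by $e_\theta$ the projection to $T_\theta$, and put $e_{c}=\sum_{\theta(c)\neq1}e_\theta$.

For $\eta\in Z^1(G_K,C)$ unramified at $q_0$, the twist $T(\eta)$ is $T$ with $g$ acting by $\eta(g)g$. It is again a module of level $N$. The reduction $\bar T$ is unchanged by twisting, and is unramified at $q_0$. For $c'\in C$, let $\nu(c')\in\End(\bar T)$ act on $\bar T_\theta$ by $(\theta(c')-1)/\pi\in\Fp$. The map $\nu$ is additive and equivariant.

Suppose that finitely many modules $T$ of level $\leq N$ are given. A {\it frame} for them consists of the following.\\
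(i) A finite Galois extension $F/K$ containing $\mu_{p^2}$ and unramified at $q_0$, such that $G_F$ acts trivially on $C$ and on each $\bar T$. We define $\Gamma$, $\Lambda$ as in \S\ref{secblocks}, and map $\Lambda$ to $C$ by $a\mapsto ac$. In this way we twist by $\Lambda$-valued cocycles and define $\nu$ on $\Lambda$.\\
(ii) A finite set $S\ni q_0$, containing the places above $p$ and $\infty$, outside which $F$ and the modules are unramified. We require that the primes above $S\setminus\{q_0\}$ generate the class group of $F$. By Shapiro's lemma and class field theory,
\begin{equation}\label{noSha}
\begin{array}{l}
\mbox{a class in $H^1(K,\Lambda)$ which is trivial at $S\setminus\{q_0\}$}\\
\mbox{and unramified elsewhere is zero.}
\end{array}
\end{equation}
(iii) A finite set $\Xi\subset G_K$ containing $\tau_0$ and topological generators of $D_v$ for all $v\in S$, such that no non-zero element of $Z^1(G_S,\bar T)$ vanishes on $\Xi$.\\
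(iv) A finite Galois extension $\Omega_0\subset K_S$ of $K$ containing $\mu_{p^{N+1}}$ and the maximal elementary abelian $p$-extension of $F$ in $K_S$. We require that each $T$, and each element of $Z^1(G_S,T)$, factor through $\Gal(\Omega_0/K)$.

We are free to take $S$, $\Xi$ and $\Omega_0$ as large as we like.

A {\it system of blocks} is a sequence of blocks $Q_1,\dots,Q_n$ with the following properties, where $q\in Q_i$. The cocycle $z_q$ is standard for $(S\cup Q_1\cup\dots\cup Q_{i-1},\{q_0\})$, and $z_q(\sigma_{q'})=0$ for $q'$ in any other block. We have $\sigma_q=\tau_0$ on $\Omega_0$. Finally, $\eta_i=\sum_{q\in Q_i}z_q$ vanishes on $\Xi$, and hence on $D_v$ for $v\in S$.

We can always add a block to a system. To do so, apply Lemmas \ref{LemEx} and \ref{LemBlock} with $\Omega$ as large as we like, with $g_j=\tau_0$ for all $j$, and with $z_q|_\Xi$ as the color. We can also discard blocks. We write $s_i$ for the element $s$ of $Q_i$, and put $Q=\bigcup Q_i$, $Q_I=\bigcup_{i\in I}Q_i$ and $\eta_I=\sum_{i\in I}\eta_i$.

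\begin{Lemma}\label{LemStar}
Let $M$ be a $\Lambda$-module, and $z\in Z^1(G_{S\cup Q},M)$ with $z(\tau_0)=0$. Then $z(\sigma_q)=s_i\sum_{q'\in Q_i}z(\tau_{q'})$ for $q\in Q_i$.
\end{Lemma}

\Proof The cocycle $z-\sum_{q'\in Q}z_{q'}\cdot z(\tau_{q'})$ is unramified outside $S$, so it factors through $\Gal(\Omega_0/K)$. It vanishes at $\tau_0$, hence at $\sigma_q$.

\medskip

We will use the following construction three times. Let $M$ be a $G_K$-module with an additive equivariant map $\nu:\Lambda\to\End(M)$, and let $z\in Z^1(G_K,M)$. Define $M\{z\}=M\oplus\Lambda$, with the action
\begin{equation}\label{ext}
g(v,a)=(gv-\nu(ga)z(g),\ ga).
\end{equation}
For $\eta\in Z^1(G_K,\Lambda)$, let $g$ act on $M[t]/(t^2)$ by $(1+t\nu(\eta(g)))g$. By direct computation, $z+tu$ is a cocycle for this action if and only if $(u-\nu(\eta)z,\eta)$ is a cocycle in $M\{z\}$. Here $\nu(\eta)z$ is the pointwise product.

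\subsection{Admissible cocycles}\label{secpoly}

Let $T$ be one of the given modules, of level $N$. We call a cocycle $z$ on $G_{S\cup Q}$ with values in $T(\eta_I)/\varpi^j$ {\it admissible} if $z(\tau_0)=0$ and
\begin{equation}\label{adm}
z(\tau_q)=e_cz(\sigma_q)\quad(q\in Q_I),\qquad z(\tau_q)=0\quad(q\in Q\setminus Q_I).
\end{equation}
For $q\in Q_I$, both $\sigma_q$ and $\tau_q$ act on $T(\eta_I)$ as $c$. A cocycle on $D_q$ satisfying (\ref{adm}) is the sum of an unramified cocycle in $(1-e_c)T$ and a cocycle in $e_cT$. The latter is inflated from the quotient of order $p$ in which $\sigma_q=\tau_q$. For every $q\in Q$, the value at $\sigma_q$ can be chosen arbitrarily. So local cocycles satisfying (\ref{adm}) modulo $\varpi^j$ lift to local cocycles in $T(\eta_I)$ satisfying (\ref{adm}).

\begin{Lemma}\label{LemUniq}
An admissible cocycle is determined by its restriction to $\Xi$.
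\end{Lemma}

\Proof Suppose that $z\neq0$ vanishes on $\Xi$. Multiplying by a power of $\varpi$, we may assume $\varpi z=0$ and regard $z$ as a cocycle in $\bar T$. By Lemma \ref{LemStar}, $z(\sigma_q)$ is constant on each block, hence so is $z(\tau_q)$. A block has $p$ elements, so the same lemma gives $z(\sigma_q)=0$, and then $z(\tau_q)=0$. Thus $z$ is unramified outside $S$, which contradicts (iii).

\medskip

Let $Z_I(T)\subset T^\Xi$ be the module of restrictions of the admissible cocycles in $T(\eta_I)$. It does not depend on the blocks outside $I$. We say that $I$ is {\it neutral} for $T$ if $Z_I(T)=Z_\emptyset(T)$.

\begin{Proposition}\label{PropPoly}
There is a function $I\mapsto{\cal M}_T(I)$ with values in a finite $O_N$-module, such that ${\cal M}_T(I)={\cal M}_T(J)$ implies $Z_I(T)=Z_J(T)$. Its degree is at most a number $d(N)$ depending only on $O$ and $N$. The order of its target is bounded independently of the system of blocks.
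\end{Proposition}

\Proof Let ${\cal C}^1$ be the module of continuous $1$-cochains $G_{S\cup Q}\to T$ which vanish at $\tau_0$, and ${\cal C}^2$ the module of continuous $2$-cochains. Both are free over $O_N$. Let $d_I$ be the differential for $T(\eta_I)$. It has degree $\leq N$ in $I$, because each $\eta_i(g)$ acts as $1$ modulo $\pi$.

In ${\cal C}^2/\varpi$, let $B=d({\cal C}^1/\varpi)$, and let $Z'$ be the space of cocycles whose classes are trivial at all $q\in Q$. Write $Z'=B\oplus B'$. The dimension of $B'$ is bounded independently of $Q$. Indeed, the local groups $H^2$ at $S$ are fixed, and $\Sha^2(G_{S\cup Q},T/\varpi)$ is dual to a subgroup of $H^1(G_S,(T/\varpi)^*)$. We lift a decomposition ${\cal C}^2/\varpi=B\oplus B'\oplus B''$ to ${\cal C}^2$, and call the first two projections $\pr_B$ and $\pr_{B'}$. Let $Z_0\subset{\cal C}^1/\varpi$ be the space of cocycles unramified outside $S$. We lift it to a direct summand $\tilde Z_0$ of ${\cal C}^1$, with a projection $\lambda$.

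Let $\ell_I(z)\in T^Q$ be the difference of the two sides of (\ref{adm}), and consider
$${\cal L}_I=(\pr_Bd_I,\ \ell_I,\ \lambda):{\cal C}^1\longrightarrow\pr_B({\cal C}^2)\oplus T^Q\oplus\tilde Z_0.$$
The cocycles $z_q\cdot b$ show that ${\cal L}_\emptyset$ is bijective modulo $\varpi$, hence bijective. Put ${\cal K}_I=1-{\cal L}_I{\cal L}_\emptyset^{-1}$. Modulo $\varpi$, the image of ${\cal K}_I$ lies in the middle summand. By Lemma \ref{LemStar}, ${\cal K}_I$ maps this summand to vectors which are constant on each block, and kills such vectors. Hence ${\cal K}_I^3\equiv0\pmod\varpi$. If $l$ is the length of $O_N$, it follows that
$${\cal L}_I^{-1}={\cal L}_\emptyset^{-1}\sum_{j<3l}{\cal K}_I^j.$$
Let $E_I$ be the restriction of this map to $\tilde Z_0$. Every admissible cocycle lies in the image of $E_I$.

Conversely, suppose that $z$ lies in this image and that $\pr_{B'}d_Iz=0$. If $d_Iz\neq0$, write $d_Iz=\varpi^jo$ with $o\not\equiv0\pmod\varpi$. Then $o$ is a cocycle modulo $\varpi$. Its class is trivial at $q\in Q$, since $z|_{D_q}$ modulo $\varpi^j$ lifts to a cocycle. So $o$ modulo $\varpi$ lies in $Z'$ and is killed by both projections, which is a contradiction. Thus $z$ is an admissible cocycle. We can therefore take ${\cal M}_T(I)=(\pr_{B'}d_IE_I,\ E_I(\cdot)|_\Xi)$ and $d(N)=3lN$.

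\begin{Corollary}\label{CorRec}
Given a system of blocks, we can add further blocks and find a non-empty set $I$ of the new ones, such that $Z_{J\cup I}(T)=Z_J(T)$ for all the given modules $T$ and all sets $J$ of old blocks.
\end{Corollary}

\Proof Add sufficiently many blocks, chosen in any way, and apply Lemma \ref{LemCW} to $I\mapsto({\cal M}_T(J\cup I))_{T,J}$.

\subsection{A Cassels--Tate pairing}

We need a version of the Cassels--Tate pairing for finite modules (cf. \cite{MS}). Let $M$ be a free $O_{2a}$-module with an action of $G_{S'}$, and $\beta:M\times M\to O_{2a}(1)$ an equivariant bilinear form. We use $\beta$ to form cup products. A {\it rigged cocycle} is a cocycle $x\in Z^1(G_{S'},M/\pi^a)$ together with lifts $x_v\in Z^1(D_v,M)$ of its restrictions, for $v\in S'$.

Given two rigged cocycles $x$ and $y$, we lift them to cochains $x'$, $y'$ in $M$. The $3$-cocycle $dx'\cup y'$ equals $d((x'-x_v)\cup y')$ on $D_v$. Hence it is $d\gamma$ for a global cochain $\gamma$. We define
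$$\mu_\beta(x,y)=\sum_{v\in S'}\inv_v\bigl(\gamma-(x'-x_v)\cup y'\bigr)\in O_{2a}.$$
This does not depend on $\gamma$, by the reciprocity law. It does not depend on $y'$. If we add $\pi^aw$ to $x'$, we can add $\pi^aw\cup y'$ to $\gamma$, so it does not depend on $x'$ either. It is linear in each of $x$, $y$ and $\beta$, and is compatible with pulling back forms along homomorphisms. We write $\beta^t$ for the transpose of $\beta$.

\begin{Lemma}\label{LemSym}
$\mu_\beta(x,y)-\mu_{\beta^t}(y,x)=\sum_{v\in S'}\inv_v(x_v\cup y_v)$.
\end{Lemma}

\Proof Write $\cup^t$ for the product defined by $\beta^t$. There is a natural bilinear homotopy ${\sf h}$ such that
$$f\cup f'-(-1)^{ij}f'\cup^tf=d{\sf h}(f,f')+{\sf h}(df,f')+(-1)^i{\sf h}(f,df')$$
for cochains $f$, $f'$ of degrees $i$, $j$. Products of two multiples of $\pi^a$ vanish. So we can compute $\mu_{\beta^t}(y,x)$ with the cochain $\gamma-x'\cup y'-{\sf h}(x',dy')$. Put $w=y'-y_v$ on $D_v$. The difference of the two local cocycles is
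$$x_v\cup y_v+x_v\cup w+w\cup^tx_v+{\sf h}(x_v,dw)=x_v\cup y_v+d{\sf h}(x_v,w).$$
This proves the lemma.

\medskip

A {\it form} on a module $T$ of level $N$ is an equivariant bilinear map $\beta:T\times T\to O_N(1)$ such that $\beta(T_\theta,T_{\theta'})=0$ unless $\theta\theta'=1$. It is then a form on every twist of $T$, and each $\nu(c')$ is skew-adjoint for $\bar\beta$. A {\it datum} is a triple ${\cal D}=(T,x,\beta)$, where $x\in Z^1(G_K,T)$ satisfies $x(\tau_0)=0$. We always take $S$ so large that $x$ is unramified outside $S$. Then $x$ vanishes on $D_q$ for $q\in Q$.

Let $2a\leq N$. An {\it extension of $x$ to $I$ modulo $\pi^a$} is an admissible cocycle $x'$ in $T(\eta_I)/\pi^a$ which agrees with $x$ on $\Xi$. We rig it by $x|_{D_v}$ for $v\in S$, and by any lifts satisfying (\ref{adm}) at $Q$. For every form $\beta'$ on $T$ we then have
\begin{equation}\label{sym}
\mu_{\beta'}(x',x')=\mu_{(\beta')^t}(x',x').
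\end{equation}
In fact, the terms for $v\in S$ in Lemma \ref{LemSym} add up to zero by the reciprocity law for $x\cup x$. At $q\in Q$, unramified cocycles contribute nothing. The remaining contribution is inflated from a quotient of order $p$ of $D_q$. It vanishes because this quotient lifts to a cyclic quotient of order $p^{N+1}$.

\subsection{Non-vanishing theorem}\label{seckey}

For a datum $(T,x,\beta)$ we put $\alpha=\bar\beta+\bar\beta^t$. We say that the datum is {\it non-degenerate} (for the field $F$ of the frame) if
$$\alpha(e_\theta\bar x(h),\bar x(h'))\neq0\quad\mbox{for some $\theta\neq1$ and some $h,h'\in G_F$.}$$

\begin{Theorem}\label{Key}
Let $(T,x,\beta)$ be a datum of level $N$, and let $T_1,\dots,T_r$ be modules of level $b\leq N$. Fix a frame for all of them for which the datum is non-degenerate. Suppose that $k_0>\max(p\dim C,\,d(b))$ and $N\geq2(k_0+p)$.

Then there are an integer $k$ with $k_0\leq k<k_0+p$, a system of blocks, a set $I$ which is neutral for all $T_j$, and an extension $x'$ of $x$ to $I$ modulo $\pi^{k+1}$, such that
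$$\mu_\beta(x',x')\not\equiv0\pmod{\pi^{k+2}}.$$
\end{Theorem}

The proof occupies the rest of this subsection. The conjugates of $c$ span $C$. So for $\theta\neq1$, the operator $e_\theta$ on $\bar T$ is a polynomial in the $\nu(gc)$, without constant term and of degree at most $(p-1)\dim C$. We can thus replace $e_\theta$ by a monomial in the definition of non-degeneracy. After conjugating $h$ and $h'$, we may assume that $\nu(c)$ is a factor of this monomial. Since $\nu(c)^p=\nu(c)$, we find $k$ in the required range and $g_1,\dots,g_k\in G_K$ such that
\begin{equation}\label{delta}
\delta=\alpha\bigl(\nu(c)\nu(g_1c)\cdots\nu(g_kc)\bar x(h),\ \bar x(h')\bigr)\neq0.
\end{equation}
We add $h$ and $h'$ to $\Xi$.

\medskip

\noindent I) Choice of the blocks.

Let $m$ be a large integer. By Corollary \ref{CorRec} we can successively choose non-empty sets of blocks $I_1,\dots,I_m$, all of whose unions are neutral for $T$ and for the $T_j$. We discard the unused blocks at each stage, and we will add one more set $I_{m+1}$ below. We write $\eta^{(j)}=\eta_{I_j}$, $Q^{(j)}=Q_{I_j}$ and $S^{(j)}=S\cup Q^{(1)}\cup\dots\cup Q^{(j-1)}$. For $Y\subset\{1,\dots,m+1\}$ we put $I_Y=\bigcup_{j\in Y}I_j$.

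Put $F_{j,0}=F$, and let $F_{j,i+1}$ be the maximal elementary abelian $p$-extension of $F_{j,i}$ unramified outside $S^{(j)}\setminus\{q_0\}$. In constructing the blocks for $I_j$, we take $\Omega\supset F_{j,3}$. So for $j\leq m$ the primes in $Q^{(j)}$ split completely in $F_{j,3}$.

For $j\leq m$, let $\tau_j$ be $\tau_q$ for one prime $q\in Q^{(j)}$. We write $[g,g']=gg'g^{-1}g'^{-1}$ and ${}^g\tau=g\tau g^{-1}$. For $J=\{j_1<\dots<j_k\}\subset\{1,\dots,m\}$ we put
$$a_J=[{}^{g_k}\tau_{j_k},[\dots,[{}^{g_1}\tau_{j_1},h]\dots]],\qquad w_J=[a_J,h'].$$
The element $w_J$ is trivial on $K_S$. It lies in $[G_F,G_F]$, so all cocycles in $\Lambda$ and in $\Lambda^*$ vanish at it. Therefore we can add blocks as in \S\ref{secdef}, using the elements $\tau_0w_J$ in place of $\tau_0$. We use each $J$ at most once. Since $\Lambda$ and $\Xi$ do not depend on $m$, the number of new blocks which we obtain is at least a positive constant times $m^k$.

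Consider the following conditions on a set $I$ of these new blocks, where $T'$ runs over $T,T_1,\dots,T_r$:
\begin{equation}\label{cond}
{\cal M}_{T'}(I_Y\cup I)={\cal M}_{T'}(I_Y)\quad\mbox{for all }Y\subset\{1,\dots,m\}\mbox{ with }\#Y\leq k-1.
\end{equation}
There are $O(m^{k-1})$ of them, of bounded degree and with bounded targets. For large $m$, Lemma \ref{LemCW} gives a non-empty solution $I_{m+1}$. For $T'=T_j$, the difference of the two sides of (\ref{cond}) has degree $\leq d(b)\leq k-1$ in $Y$. So it vanishes for all $Y$.

We fix a set $J$ which was used for a prime in $Q^{(m+1)}$, and put $U=J\cup\{m+1\}$. Then $I_U$ is neutral for all $T_j$, and $I_Y$ is neutral for $T$ for every proper subset $Y$ of $U$. We will show that $I=I_U$ has the required properties.

\medskip

\noindent II) Vanishing at Frobenius elements.

For $Y\subset U$, put $R_Y=O_1[t_j:j\in Y]/(t_j^2)$ and $t_Y=\prod_{j\in Y}t_j$. Let $\bar T_Y=\bar T\otimes R_Y$, with $g$ acting by $\prod_{j\in Y}(1+t_j\nu(\eta^{(j)}(g)))g$. We call a cocycle $z$ in $\bar T_Y$ {\it reduced} if it is unramified outside $(S\setminus\{q_0\})\cup Q_{I_Y}$, and if $z$ modulo $t_j$ is unramified at $Q^{(j)}$ for every $j\in Y$.

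\begin{Lemma}\label{LemRed}
If $z$ is a reduced cocycle in $\bar T_Y$ and $i\in U\setminus Y$, then $z$ vanishes on $D_q$ for all $q\in Q^{(i)}$.
\end{Lemma}

\Proof We must show $z(\sigma_q)=0$. For $Y'\subset\{1,\dots,m\}$, let $H_{Y'}$ be the subgroup of $G_F$ on which $\eta^{(j)}$ vanishes for all $j\in Y'$. It is normal in $G_K$, and contains $h$, $h'$ and all $a_{J'}$.

Suppose first that $i$ is larger than every element of $Y$. Then $z$ factors through $\Gal(F_{i,2}/K)$. This settles the case $i\leq m$. If $i=m+1$, then $z(\sigma_q)=z(w_{J'})$ for some $J'$. This is zero because $z$ is a homomorphism on $H_Y$.

Now suppose that $j=\max Y>i$. We use induction on $\#Y$. Put $Y'=Y\setminus\{j\}$ and write $z=z'+t_ju$. Then $z'$ is reduced. Let $M=\bar T_{Y'}\{z'\}$ as in (\ref{ext}), and $u^\flat=u-\nu(\eta^{(j)})z'$. Thus $(u^\flat,\eta^{(j)})$ is a cocycle in $M$.

We claim that for $q'\in Q^{(j)}$, the element $\sigma_{q'}$ acts trivially on $M$, and that $y(\sigma_{q'})=0$ for all cocycles $y$ in $M^*$ unramified outside $S^{(j)}\setminus\{q_0\}$. Both $M$ and $y$ factor through $\Gal(F_{j,3}/K)$, so this is clear for $j\leq m$. If $j=m+1$, we may replace $\sigma_{q'}$ by some $w_{J'}$. Since $\#Y'\leq k-1$, there is $l\in J'\setminus Y'$. The conjugates of $\tau_l$ lie in $H=H_{Y'}$. Hence $a_{J'}\in[H,H]$ and $w_{J'}\in[[H,H],H]$. The group $H$ acts trivially on the two graded pieces of $M^*$. So its image in the affine group of $M^*$, under the action $v\mapsto gv+y(g)$, is nilpotent of class at most $2$. This proves the claim.

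By Lemma \ref{LemEx}, applied to each $q'\in Q^{(j)}$, there is a cocycle $(u_0,\eta_0)$ in $M$ with the same values as $(u^\flat,\eta^{(j)})$ at all these $\tau_{q'}$. It is unramified at $q_0$ and outside $S^{(j)}\cup Q^{(j)}$, and its class is trivial at $S^{(j)}\setminus\{q_0\}$. By (\ref{noSha}) we can change it by a coboundary so that $\eta_0=\eta^{(j)}$. Then $z''=u^\flat-u_0$ is a cocycle in $\bar T_{Y'}$, unramified outside $(S\setminus\{q_0\})\cup Q_{I_{Y'}}$.

For $l\in Y'$, the quotient of $M$ by $t_l\bar T_{Y'}$ is unramified at $Q^{(l)}$. So $u_0$ modulo $t_l$ is unramified there, and $z''$ is reduced. By induction $z'(\sigma_q)=z''(\sigma_q)=0$. The first equality shows that $\sigma_q$ acts trivially on $M$, whence $u_0(\sigma_q)=0$. Therefore $u(\sigma_q)=0$, and the lemma is proved.

\medskip

\noindent III) Construction of $x'$.

For $Y\subsetneq U$, let $x(Y)$ be the extension of $x$ to $I_Y$ modulo $\pi^N$, which exists by neutrality. We prove the following by induction on $\#Y$, for $\emptyset\neq Y\subset U$.

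\smallskip
\noindent(a) $\tilde x_Y=\sum_{Y'\subsetneq Y}\Delta_{Y'}x$ is an extension of $x$ to $I_Y$ modulo $\pi^{\#Y}$.\\
(b) If $Y\neq U$, then $\Delta_Yx\equiv0\pmod{\pi^{\#Y}}$, and $X_Y=\sum_{Y'\subset Y}t_{Y'}\,\Delta_{Y'}x/\pi^{\#Y'}$ is a reduced cocycle in $\bar T_Y$.
\smallskip

Statement (b) is trivially true for $Y=\emptyset$. Call a function $f$ on the subsets of $Y$ {\it integral} if each $\Delta_{Y'}f$ is divisible by $\pi^{\#Y'}$. Such a function is obtained from the polynomial $\sum t_{Y'}\Delta_{Y'}f/\pi^{\#Y'}$ by putting $t_j\in\{0,\pi\}$. Since $t_j^2=\pi t_j$ at these points, products of integral functions are integral, and their polynomials modulo $\pi$ multiply as in $R_Y$. The action of $g$ on $T(\eta_{I_{Y'}})$ is an integral function of $Y'$, and its polynomial gives the action on $\bar T_Y$.

Let $f(Y')=x(Y')$ for $Y'\subsetneq Y$, and $f(Y)=\tilde x_Y$. Then $\Delta_Yf=0$, so $f$ is integral by induction. The function $Y'\mapsto d_{I_{Y'}}f(Y')$ is integral and vanishes on the proper subsets of $Y$. Hence its value at $Y$ is divisible by $\pi^{\#Y}$, so $\tilde x_Y$ is a cocycle modulo $\pi^{\#Y}$.

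For $i\in Y$ and $q\in Q^{(i)}$, the alternating sum of the conditions (\ref{adm}) gives
$$\tilde x_Y(\tau_q)-e_c\tilde x_Y(\sigma_q)=-e_c(\Delta_{Y\setminus\{i\}}x)(\sigma_q).$$
This is divisible by $\pi^{\#Y}$, by Lemma \ref{LemRed} for $X_{Y\setminus\{i\}}$. Clearly $\tilde x_Y$ is unramified at the other blocks and agrees with $x$ on $\Xi$. This proves (a).

If $Y\neq U$, Lemma \ref{LemUniq} gives $x(Y)\equiv\tilde x_Y\pmod{\pi^{\#Y}}$. So $x(\cdot)$ is integral on the subsets of $Y$, and $X_Y$ is a cocycle. It is reduced because $X_Y\equiv X_{Y\setminus\{j\}}\pmod{t_j}$. This proves (b).

We define $x'=\tilde x_U$.

\medskip

\noindent IV) Computation of the pairing.

Write $dx'=\pi^{k+1}o$, $\eta=\eta^{(m+1)}$ and $X=X_J$. Define a cochain $u$ in $\bar T_J$ by
$$\sum_{Y\subsetneq U}t_Y\,\Delta_Yx/\pi^{\#Y}=X+t_{m+1}u.$$
By III), the differential of this cochain in $\bar T_U$ is $t_U\bar o$. Thus
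\begin{equation}\label{du}
du+\nu(\eta)\cup X=t_J\bar o.
\end{equation}
For $v\in S$, all $x(Y)$ coincide with $x$ on $D_v$. So on $D_v$ we have $x'=x$, $o=0$, $u=0$ and $X=\bar x$. Therefore we can use a cochain of the form $\pi^{k+1}\gamma$ in the definition of $\mu_\beta$, where $d\bar\gamma=\bar o\cup\bar x$. Since $\bar x$ vanishes on $D_q$ for $q\in Q$, we get
\begin{equation}\label{mu}
\mu_\beta(x',x')/\pi^{k+1}\equiv\sum_v\inv_v(\bar\gamma)\pmod\pi.
\end{equation}

Let ${\sf B}:\bar T_J\times\bar T_J\to O_1(1)$ be the coefficient of $t_J$ in the $R_J$-bilinear extension of $\bar\beta$. It is equivariant, because the $\nu(c')$ are skew-adjoint. Define a $2$-cocycle $\Phi$ with values in $\Hom(\Lambda,O_1(1))$ by
$$\Phi(g,g')(a)={\sf B}(\nu(a)X(g),\ gX(g')).$$
We form $u\cup X$ using ${\sf B}$. Both $\Phi$ and $u\cup X$ vanish on $D_v$ for all $v\in S\cup Q_{I_U}$. For $v\in S$ this is clear. For $v\in Q^{(m+1)}$, $X$ vanishes on $D_v$ by Lemma \ref{LemRed}. For $v\in Q^{(i)}$ with $i\in J$, the same lemma for $X_{U\setminus\{i\}}$ shows that $X$ and $u$ are divisible by $t_i$ on $D_v$.

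By (\ref{noSha}) and duality, $\Phi=d\omega$ for a cochain $\omega$ unramified outside $(S\setminus\{q_0\})\cup Q_{I_J}$. This cochain is a homomorphism on the absolute Galois group of $F_{m+1,2}$, and factors through $\Gal(F_{m+1,3}/K)$. By (\ref{du}),
$$u\cup X-\eta\cup\omega-\bar\gamma$$
is a global $2$-cocycle in $O_1(1)$. We apply the reciprocity law to it. The cocycle $\eta$ vanishes on $D_v$ for $v\in S\cup Q_{I_J}$. Identifying $O_1(1)$ with $O_1$ by $\zeta$, we obtain from (\ref{local})
\begin{equation}\label{sumomega}
\sum_v\inv_v(\bar\gamma)=\pm\sum_{q\in Q^{(m+1)}}\omega(\sigma_q)(1)=\pm\sum_{J'}\omega(w_{J'})(1).
\end{equation}
Here $J'$ runs over the sets used for $Q^{(m+1)}$. They are distinct, and $J$ is one of them.

On $H_J$ we have $\omega(gg')=\omega(g)+\omega(g')-\Phi(g,g')$. Hence
$$\omega(w_{J'})(1)=\Phi(h',a_{J'})(1)-\Phi(a_{J'},h')(1)=-({\sf B}+{\sf B}^t)(\nu(c)X(a_{J'}),X(h')).$$
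For $g'\in H_J$ we have $X([g,g'])=(g-1)X(g')$. The element ${}^g\tau_j$ acts on $\bar T_J$ by $1+t_j\nu(gc)$ if $j\in J$, and trivially otherwise. So $X(a_{J'})=0$ for $J'\neq J$, and
$$X(a_J)=t_J\,\nu(g_1c)\cdots\nu(g_kc)\bar x(h).$$
Thus (\ref{sumomega}) equals $\pm\delta$. By (\ref{delta}) and (\ref{mu}), Theorem \ref{Key} follows.

\section{Twists of minimal Selmer rank}

\subsection{Gluing}\label{secglue}

A datum coming from a Selmer class need not be non-degenerate; for example, $\bar x$ may vanish on $G_F$. We remedy this by gluing.

Let $(T,x,\beta)$ and $(T',x',\beta')$ be data of level $N$ on the same graded $O_N$-module. Suppose that the actions, the cocycles and the forms are congruent modulo $\pi$. Put $P=\{(v,v')\in T\times T':v\equiv v'\bmod\pi\}$. Then
$$\bigl(P/\pi^{N-1}P,\ (x,x'),\ (\beta'-\beta)/\pi\bigr)$$
is a datum of level $N-1$, which we call the {\it glued} datum.

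An {\it elementary step} on ${\cal D}=(T,x,\beta)$ is the following operation. Take a frame for $T$ and for any finite list of other modules, such that $\bar x$ vanishes on $G_F$. This is possible because $\bar x$ is unramified at $q_0$. By Corollary \ref{CorRec}, choose $I\neq\emptyset$ which is neutral for all these modules. Put $\eta=\eta_I$, and let $x'$ be the extension of $x$ to $I$ modulo $\pi^N$. By Lemma \ref{LemUniq} we have $x'\equiv x\pmod\pi$. We glue ${\cal D}$ and $(T(\eta),x',\beta)$ to obtain ${\cal D}^+=(T^+,x^+,\beta^+)$.

Writing $v+tw$ for $(v,v+\pi w)$, we have $\bar T^+=\bar T[t]/(t^2)$ with the action $(1+t\nu(\eta(g)))g$. The form $\bar\beta^+$ is the coefficient of $t$ in $\bar\beta$. We have $\bar x^+=\bar x+tu$, where $u=(x'-x)/\pi$ vanishes on $D_v$ for $v\in S$ and on $\Xi$.

\begin{Lemma}\label{LemU}
$u(\tau_q)=0$ for all $q\in Q_I$.
\end{Lemma}

\Proof Since $x$ vanishes on $D_q$, (\ref{adm}) gives $u(\tau_q)=e_cu(\sigma_q)$. By our choice of $F$, $\bar T\{\bar x\}$ is a $\Lambda$-module. So Lemma \ref{LemStar} gives $(u(\sigma_q),0)=s_i\sum_{q'\in Q_i}(u(\tau_{q'}),1)$ for $q\in Q_i$. Hence $u(\sigma_q)$ and $u(\tau_q)$ are constant on the block, and the sum is zero.

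\medskip

A {\it difference} of a cocycle $x$ is an element
$$e_\theta(x(g)-x(g'))\quad\mbox{with }\theta(gc)\neq1,\ \theta(g'c)\neq1.$$
We say that a datum has property (P) if $\alpha(\xi,\xi')\neq0$ for two differences $\xi$, $\xi'$ of $\bar x$.

Let $G_K$ act on $\bar T^+$ by the affine maps $v\mapsto gv+\bar x^+(g)$. By Lemma \ref{LemU}, $\tau_q$ fixes $0$ for $q\in Q_I$. So ${}^g\tau_q$ acts by
\begin{equation}\label{affine}
v\longmapsto v+t\nu(gc)(v-\bar x(g)).
\end{equation}

\begin{Proposition}\label{PropFour}
Suppose that ${\cal D}$ has property {\rm (P)}, and let $(T^\sharp,x^\sharp,\beta^\sharp)$ be obtained from it by four elementary steps. Then it is non-degenerate for any $F$ which is generated by the field cut out by $\bar T^\sharp$ and a Galois extension unramified at the primes used in these steps.
\end{Proposition}

\Proof Let $\xi=e_\theta(\bar x(g_1)-\bar x(g_2))$ and $\xi'=e_{\theta^{-1}}(\bar x(g_3)-\bar x(g_4))$ be differences with $\alpha(\xi,\xi')\neq0$. We have $\bar T^\sharp=\bar T[t_1,\dots,t_4]/(t_i^2)$, and $\alpha^\sharp$ is the coefficient of $t_1t_2t_3t_4$ in $\alpha$. Let $\tau_i$ be $\tau_q$ for a prime $q$ used in the $i$-th step. The earlier steps are unramified at $q$, and the later ones are trivial on $D_q$. So ${}^{g_i}\tau_i$ acts on $\bar T^\sharp$ by $v\mapsto v+t_i\nu(g_ic)(v-\bar x^\sharp(g_i))$.

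It follows that $h=[{}^{g_1}\tau_1,{}^{g_2}\tau_2]$ acts as the translation by
$$\bar x^\sharp(h)=t_1t_2\,\nu(g_1c)\nu(g_2c)(\bar x(g_1)-\bar x(g_2)).$$
In particular $h\in G_F$. We define $h'$ in the same way from the indices $3$ and $4$. Then $\alpha^\sharp(e_\theta\bar x^\sharp(h),\bar x^\sharp(h'))$ is a unit multiple of $\alpha(\xi,\xi')$.

\subsection{The prime $2$}\label{sectwo}

We will start from a datum satisfying
\begin{equation}\label{start}
\mbox{$\beta$ is symmetric, $\bar\beta\neq0$, and the differences of $\bar x$ span $\bar T$.}
\end{equation}
For odd $p$ this implies (P), since $\alpha=2\bar\beta$. For $p=2$ we have $\pi=-2$ and $\alpha=0$.

\begin{Proposition}\label{PropTwo}
Let $p=2$, and suppose that ${\cal D}$ satisfies {\rm (\ref{start})}. We can perform an elementary step so that ${\cal D}^+$ is congruent modulo $\pi$ to a datum ${\cal D}^-$ whose form is skew-symmetric. The datum glued from ${\cal D}^-$ and ${\cal D}^+$ has property {\rm (P)}.
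\end{Proposition}

\Proof Put $\tilde\Lambda=(\Z/2^N)[\Gamma]$. Let $\tilde\nu:\tilde\Lambda\to\End(T)$ be the additive equivariant map with $\tilde\nu(1)=e_c$. It lifts $\nu$. Its values are self-adjoint for $\beta$, because $\theta=\theta^{-1}$. Define $M=T\oplus\tilde\Lambda$ by the formula (\ref{ext}), using $\tilde\nu$ and $x$. The element $(0,1)$ is fixed by $\tau_0$.

When we construct the blocks, Lemma \ref{LemEx} gives for each candidate prime $q$ a cocycle $(u_q,\tilde z_q)$ in $M$ with value $(0,1)$ at $\tau_q$. We take $\tilde z_q$ modulo $2$ as the standard cocycle $z_q$, and include $\bar u_q|_\Xi$ in the color. After choosing $I$, we put
$$\tilde\eta=\sum_{q\in Q_I}\tilde z_q,\qquad u^-=\sum_{q\in Q_I}u_q+\tilde\nu(\tilde\eta)x.$$
Let $T^-=T[t]/(t^2)$ with the action $(1+t\tilde\nu(\tilde\eta(g)))g$. Then $x^-=x+tu^-$ is a cocycle in $T^-$ which vanishes at $\tau_0$. The formula
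$$\beta^-(v+tw,\ v'+tw')=\beta(w,v')-\beta(v,w')$$
defines a skew-symmetric form on $T^-$. Let ${\cal D}^-$ be this datum, reduced to level $N-1$.

The actions and the forms of ${\cal D}^-$ and ${\cal D}^+$ agree modulo $2$. So $\bar u^--u$ is a cocycle in $\bar T$. It is unramified outside $S$ by Lemma \ref{LemU}, and it vanishes on $\Xi$ by our choice of the colors. Hence it is zero, and the two data are congruent.

The glued form $\beta^\sharp=(\beta^+-\beta^-)/\pi$ satisfies $\beta^\sharp+(\beta^\sharp)^t=-\beta^+$. So it suffices to find two differences of $\bar x^+$ on which $\bar\beta^+$ is not zero. Take differences $\xi=e_\theta(\bar x(g)-\bar x(g'))$ and $\xi'$ of $\bar x$ with $\bar\beta(\xi,\xi')\neq0$. By (\ref{affine}), for $q\in Q_I$ the difference $e_\theta(\bar x^+({}^{g'}\tau_q\cdot g)-\bar x^+(g))$ is a unit multiple of $t\xi$. It pairs non-trivially with any difference of $\bar x^+$ which lifts $\xi'$.

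\subsection{Minimality theorem}\label{secmin}

Let $F_0/K$ be a finite Galois extension containing $\mu_{p^2}$. Let $S_0$ be a finite set containing the places above $p$ and $\infty$, the primes ramified in $F_0$, and the bad primes of $A$. We call a homomorphism $\varphi$ from $G_K$ to a finite group {\it Scholz} if every prime $q\notin S_0$ at which it ramifies splits completely in $F_0$, and satisfies $\varphi(\sigma_q)=1$ for a suitable choice of $\sigma_q$.

Let ${\cal G}$ be a finite group with a normal elementary abelian $p$-subgroup ${\cal N}$. Fix a surjection $\bar\varphi:G_K\to{\cal G}/{\cal N}$ through which $G_{F_0}$ acts trivially on ${\cal N}$. We call a lift $\varphi:G_K\to{\cal G}$ {\it anchored} if for every $c\neq1$ in ${\cal N}$, there is a prime $q\notin S_0$ such that $\varphi(\tau_q)=c$ generates the image of inertia. An anchored lift is surjective. Let ${\cal F}$ be the set of anchored Scholz lifts of $\bar\varphi$.

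\begin{Theorem}\label{Twist}
Suppose that ${\cal F}$ is not empty. Let ${\cal R}$ be a set of irreducible representations of ${\cal G}$ which are non-trivial on ${\cal N}$, and suppose that ${\cal R}$ is stable under duality. Assume that for all $\varphi\in{\cal F}$ and $\rho\in{\cal R}$, the field cut out by $\rho\circ\varphi$ is linearly disjoint from $K_A$. Then there is $\varphi\in{\cal F}$ such that $m_p(\psi,\rho\circ\varphi)\leq\epsilon(\psi,\rho)$ for all $\psi$ and all $\rho\in{\cal R}$.
\end{Theorem}

\Proof Choose $\varphi\in{\cal F}$ for which $\sum_{\psi,\rho}m_p(\psi,\rho\circ\varphi)$ is minimal. Suppose that the inequality fails for $V=W_\psi\otimes(\rho\circ\varphi)^\vee$. Take $O$ so large that all the representations in this sum are defined over its field of fractions. Choose $c\in{\cal N}$ with $\rho(c)\neq1$. Let $C$ be the submodule generated by $c$, and let $q_0\notin S_0$ be a prime with $\varphi(\tau_0)=c$. All our representations are then graded as in \S\ref{secdef}, and $V^C=0$. Twisting them by $\eta$ amounts to replacing $\varphi$ by $\eta\varphi$.

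\medskip

\noindent I) The initial datum.

Let $\beta$ be the canonical symmetric form on ${\cal V}=V\oplus V^*(1)$. By Lemma \ref{LemV} (2) there are non-zero classes $x_1\in H^1_f(K,V)$ and $x_2\in H^1_f(K,V^*(1))$. If $V$ is symplectic, these spaces have dimension at least $2$. In that case we take $x_2$ not proportional to the image of $x_1$ under $V\simeq V^*(1)$. We represent $(x_1,x_2)$ by a cocycle $x$ with $x(\tau_0)=0$. Let $T\subset{\cal V}$ be the $O$-span of the differences of $x$. It is finitely generated, graded, and stable under $G_K$.

For each $\theta\neq1$ choose $g_\theta$ with $\theta(g_\theta c)\neq1$, taking $g_\theta=1$ if $\theta(c)\neq1$. Then $v_0=\sum e_\theta x(g_\theta)$ is fixed by $c$. We replace $x$ by $x+dv_0$. This changes neither $x(\tau_0)$ nor the differences. The $\theta$-component of the new value at $g$ is $e_\theta(x(gg_{g^{-1}\theta})-x(g_\theta))$, which is a difference. So $x$ now takes values in $T$.

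In particular $T\otimes\Q$ projects onto both $V$ and $V^*(1)$. If $\beta$ vanished on it, it would be the graph of an alternating isomorphism $V\to V^*(1)$ sending $x_1$ to $x_2$. We have excluded this. So after scaling $\beta$, the reductions of $(T,x,\beta)$ are data satisfying (\ref{start}).

\medskip

\noindent II) Neutral twists preserve the Selmer groups.

Let ${\cal T}$ be a list consisting of $T$ and one graded stable lattice in each of the representations in our sum. Let $T'$ be one of these lattices or a twist of one. Let $Z_v\subset Z^1(D_v,T')$ be the module of cocycles whose rational class lies in $H^1_f$; for $v=q_0$ we also require vanishing at $\tau_0$. For $v\nmid p$ the condition on the class is empty. Put
$$\Sel_a(T')=\{z\in Z^1(G_S,T'/\pi^a): z|_{D_v}\mbox{ lifts to $Z_v$ for all }v\in S\}.$$
This is independent of $S$ when $S$ is large. Since $Z_v$ is saturated, $\Sel_a(T')$ is the $\pi^a$-torsion of the cofinitely generated module $\Sel_\infty(T')=\varinjlim\Sel_a(T')$. The Tate module of $\Sel_\infty(T')$ consists of the cocycles in $T'$ which lie in every $Z_v$. Its rank is $\dim H^1_f(K,T'\otimes\Q)+{\rm rank}\,(1-e_c)T'$. Choose $b_0$ such that $\pi^{b_0}$ kills the quotient of $\Sel_\infty(T')$ by its divisible part, for all $T'\in{\cal T}$. We fix
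$$b=b_0+1,\qquad k_0>\max(b_0+7,\ p\dim C,\ d(b)),\qquad N=2(k_0+p)+6.$$

Take a frame with $F\supset F_0$ and $S\supset S_0$, such that $\varphi$ and all $T'/\pi^{N+1}$ factor through $\Gal(\Omega_0/K)$. For $q\in Q_I$, the homomorphism $\eta_I\varphi$ sends both $\sigma_q$ and $\tau_q$ to $c$. Since $\eta_I$ vanishes on $D_v$ for $v\in S$, we have $\eta_I\varphi\in{\cal F}$. A cocycle of $D_q$ in $T'(\eta_I)$ is rationally a coboundary, so it satisfies $z(\tau_q)=(c-1)(\sigma_q-1)^{-1}z(\sigma_q)$, with $z(\sigma_q)$ arbitrary. Modulo $\pi^N$ this is (\ref{adm}). The conditions at $v\in S$ can be read off from $z|_\Xi$.

Suppose that $I$ is neutral for all $T'/\pi^b$. Then $\Sel_b(T'(\eta_I))\simeq\Sel_b(T')$. By our choice of $b$, no corank increases. By the minimality of $\varphi$, no corank decreases. Therefore
\begin{equation}\label{same}
\Sel_\infty(T'(\eta_I))\simeq\Sel_\infty(T')\quad\mbox{for all }T'\in{\cal T}.
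\end{equation}
In particular $\eta_I\varphi$ is again minimal. So we can add the lattices $T'(\eta_I)$ to the list and repeat this argument, for $\varphi$ and $\eta_I\varphi$ together, with the same $b_0$.

\medskip

\noindent III) The contradiction.

We start from the reduction of $(T,x,\beta)$ modulo $\pi^N$. If $p=2$ we first apply Proposition \ref{PropTwo}. Then, for every $p$, we apply Proposition \ref{PropFour}. At each elementary step we take a frame as in II), require neutrality for the current list modulo $\pi^b$, and then enlarge the list.

We obtain a non-degenerate datum $(T^\sharp,x^\sharp,\beta^\sharp)$, which we reduce to level $N-6$. It has graded equivariant maps $\pr_j:T^\sharp\to T_j/\pi^{N-6}$, where the $T_j$ are the twists of $T$ in the list. By construction $\pr_jx^\sharp\in\Sel_{N-6}(T_j)$, and
\begin{equation}\label{decomp}
\pi^{n}\beta^\sharp=\sum_j\pm\pr_j^*\beta+\beta',
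\end{equation}
where $n\leq6$ is the number of gluings and $\beta'$ is a skew-symmetric form. (For odd $p$ we have $\beta'=0$.)

We apply Theorem \ref{Key} to this datum and the list modulo $\pi^b$, with a frame as in II) whose field $F$ is as in Proposition \ref{PropFour}. We get $k\geq k_0$, $I$ and $x'$ such that
\begin{equation}\label{nonzero}
\mu_{\beta^\sharp}(x',x')\not\equiv0\pmod{\pi^{k+2}}.
\end{equation}
Put $y=\pr_jx'$. It lies in $\Sel_{k+1}(T_j(\eta_I))$, and its local lifts $y_v$ come from $Z_v$. By (\ref{same}), $\pi^{b_0}y$ is the reduction of a cocycle $z$ in $T_j(\eta_I)$ which lies in every $Z_v$. Using $z$ as the lift and $\gamma=0$, we get
$$\pi^{b_0}\mu_\beta(y,y)=-\sum_v\inv_v\bigl((z-\pi^{b_0}y_v)\cup y_v\bigr)=0.$$
The last equality holds because $Z_v$ is isotropic. Indeed, $H^2(K_v,O(1))$ has no torsion, and the local groups $H^1_f$ of a representation and of its Tate dual annihilate each other (\cite{BK} Proposition 3.8).

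By (\ref{sym}) we also have $2\mu_{\beta'}(x',x')=0$. Since $2$ divides $\pi$ in $O$, (\ref{decomp}) implies that $\pi^{b_0+7}\mu_{\beta^\sharp}(x',x')=0$ in $O_{2k+2}$. As $k>b_0+7$, this contradicts (\ref{nonzero}). Theorem \ref{Twist} is proved.

\section{Solvable extensions and examples}\label{secsolv}

\subsection{Lifting Scholz homomorphisms}

Fix $i_0\geq2$. Let $F_0$ and $S_0$ be as in \S\ref{secmin}, with $\mu_{p^{i_0}}\subset F_0$. In this section $\Gamma=\Gal(F_0/K)$ and $\Lambda=\Fp[\Gamma]$. Consider the free pro-$p$ group on $\Gamma\times\{1,\dots,n\}$, with its action of $\Gamma$. Let $P_{n,i}$ be its quotient by the $(i+1)$-th term of the lower $p$-central series. So $P_{n,0}=1$, and the exponent of $P_{n,i}$ divides $p^i$. The kernel ${\cal N}_{n,i}$ of $P_{n,i}\to P_{n,i-1}$ is central and elementary abelian. All homomorphisms $G_K\to P_{n,i}\rtimes\Gamma$ below lift the natural map to $\Gamma$.

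\begin{Lemma}\label{LemShrink}
Given $n$, $i$ and $r$, there is $m$ with the following property. Any $r$ elements of the augmentation ideal of $\Fp[P_{m,i}\times P_{m,i}]$ are killed by the map induced by some $\Gamma$-equivariant surjection $P_{m,i}\to P_{n,i}$.
\end{Lemma}

\Proof Take $m=nm'$, and index the generators of $P_{m,i}$ over $\Gamma$ by pairs $(l,j)$ with $l\leq n$ and $j\leq m'$. For a set $I$ of pairs, let $f_I$ send the generator $(l,j)$ to the $l$-th generator of $P_{n,i}$ if $(l,j)\in I$, and to $1$ otherwise. The image of a group element in $\Fp[P_{n,i}\times P_{n,i}]$ is a product of factors $1+\chi(g-1)$, where $\chi$ is an indicator variable of $I$. The augmentation ideal of this ring is nilpotent. So the images of the given elements are functions of $I$ whose degree is bounded independently of $m$, and they vanish at $\emptyset$. For large $m'$, we apply Lemma \ref{LemCW} successively for $l=1,\dots,n$. We find a common zero $I$ which contains a pair $(l,j)$ for every $l$. Then $f_I$ is surjective.

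\medskip

We refer to composition with such a surjection as {\it shrinking}. It preserves surjectivity and the Scholz property. Write ${\cal N}={\cal N}_{m,i}$. By shrinking we can kill a bounded number of elements of $P_{m,i}$ or of ${\cal N}\otimes{\cal N}$.

We can also kill a linear form on a subspace of $H^1(P_{m,i-1}\rtimes\Gamma,{\cal N}^*)$, in the sense that it vanishes on all classes pulled back from the smaller group and module. To see this, write the form on cocycles as $y\mapsto\sum_j\langle y(u_j\gamma_j),c_j\rangle$ with $u_j\in P_{m,i}$, $\gamma_j\in\Gamma$ and $c_j\in{\cal N}$. It suffices to kill $\sum_{\gamma_j=\gamma}((u_j,c_j)-(u_j,1))$ for each $\gamma\in\Gamma$.

\begin{Proposition}\label{PropLift}
Let $1\leq i\leq i_0$ and $n\geq1$. There is $m$ such that every surjective Scholz homomorphism $\bar\varphi:G_K\to P_{m,i-1}\rtimes\Gamma$ has, after shrinking, an anchored Scholz lift to $P_{n,i}\rtimes\Gamma$.
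\end{Proposition}

\Proof We shrink five times. Each time, the number of elements to be killed is bounded in terms of $F_0$ and $S_0$. So the successive numbers of generators can be fixed in advance. We write ${\cal N}$ for the current kernel.

\smallskip

(1) We first shrink so that $\bar\varphi(D_v)\subset\Gamma$ for $v\in S_0$. Then $\bar\varphi$ lifts locally at $S_0$. At an unramified prime it has an unramified lift. At a ramified prime $q\notin S_0$ it has a lift which kills $\sigma_q$, because ${\rm N}q\equiv1\pmod{p^{i}}$. So the obstruction to a global lift lies in $\Sha^2(K,{\cal N})$. It is a linear form on $\Sha^1(K,{\cal N}^*)$, whose elements are inflated from $\Gamma$. We kill it by shrinking, and obtain a lift $\varphi$.

\smallskip

(2) Let $S'$ be the union of $S_0$ and the set of primes ramified in $\varphi$. For $v\in S'\setminus S_0$, let $\delta_v\in H^1(K_v,{\cal N})$ be the class which changes $\varphi|_{D_v}$ into a local lift as in (1). Put $\delta_v=0$ for $v\in S_0$. We shrink to kill the linear form $y\mapsto\sum_v\langle\delta_v,y\rangle_v$ on the classes inflated from the image of $\bar\varphi$.

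By the Chebotarev density theorem, there is a finite set $Q$ of primes outside $S'$, split completely in the field cut out by $\bar\varphi$, such that every class in $H^1(G_{S'},{\cal N}^*)$ trivial at $Q$ is inflated from that image. By duality, $(\delta_v)$ comes from $H^1(G_{S'\cup Q},{\cal N})$. We twist $\varphi$ by such a class. Then $\varphi$ satisfies the Scholz condition outside $Q$. For $q\in Q$, the elements $a_q=\varphi(\sigma_q)$ and $b_q=\varphi(\tau_q)$ lie in ${\cal N}$, which we now write additively.

\smallskip

(3) We shrink so that $\sum_qb_q\otimes a_q=0$. Put ${\cal W}=\{\lambda\in\Fp^Q:\sum\lambda_qb_q=0\}$. Then $a=(a_q)$ lies in ${\cal W}\otimes{\cal N}$. For $\lambda\in{\cal W}$ put $g_\lambda=\prod_{q\in Q}\tau_q^{\lambda_q}$, which lies in the kernel of $\varphi$.

We construct blocks for $F=F_0$ and $S^\circ=Q$, where $S$ consists of $S'\cup Q$ and the earlier blocks. Suppose that $\sigma_{q'}=g_\lambda$ on a large field $\Omega\subset K_S$. Then $y(\sigma_{q'})=\sum\lambda_qy(\tau_q)$ for all $y\in Z^1(G_S,\Lambda^*)$. By (\ref{local}) and duality, there is a standard cocycle $z_{q'}$ with $z_{q'}(\sigma_q)=\lambda_q$ for all $q\in Q$. Moreover, $\varphi$ and the cocycles of the earlier blocks are trivial at $\sigma_{q'}$.

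The cocycle $\eta_j$ of such a block has a vector of values $\lambda^{(j)}=(\eta_j(\sigma_q))_{q\in Q}\in{\cal W}$. Let ${\cal W}'$ be the span of the vectors obtained so far. If its codimension is at least $p\,\#\Lambda$, we apply Lemma \ref{LemBlock} to that many elements $\lambda$ which are independent modulo ${\cal W}'$. This enlarges ${\cal W}'$. So we eventually have $\dim{\cal W}/{\cal W}'<p\,\#\Lambda$.

We shrink once more to kill the image of $a$ in $({\cal W}/{\cal W}')\otimes{\cal N}$. Then $a=\sum_j\lambda^{(j)}\otimes c_j$ with $c_j\in{\cal N}$. We twist $\varphi$ by $-\sum_j\eta_jc_j$. The result kills $\sigma_q$ for all $q$ in $Q$ and in the blocks, and is unchanged up to conjugation at $S'$. So it is Scholz.

\smallskip

(4) Finally, for each non-zero $c\in{\cal N}$ in turn, we construct a block with $S^\circ=\emptyset$ and $g_j=1$, where $S$ contains all the primes used so far. We twist by $\eta c$, where $\eta$ is its cocycle. The lift remains Scholz and becomes anchored.

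\subsection{Proof of Theorem \ref{Main}}

We may assume that $K'/K$ is Galois and contains $K_A$. We call an irreducible Artin representation $\rho$ {\it $p$-minimal} if $m_p(\psi,\rho)\leq\epsilon(\psi,\rho)$ for all $\psi$.

We use induction on $\#G$, the case $G=1$ being trivial. The Fitting subgroup of a solvable group $G\neq1$ is not contained in the Frattini subgroup. So $G=PH$ with a normal $p$-subgroup $P$ and a proper subgroup $H$. Let $L_H/K$ be an $H$-extension satisfying the theorem. Take $i_0\geq2$ at least equal to the length of the lower $p$-central series of $P$. Put $F_0=L_HK'(\mu_{p^{i_0}})$ and $\Gamma_1=\Gal(F_0/L_H)\subset\Gamma$, and take $S_0\supset\Sigma$.

We call an irreducible representation of $P_{n,i}\rtimes\Gamma$ {\it relevant} if it is trivial on $\Gamma_1$ and non-trivial on $P_{n,i}$. Let $\varphi:G_K\to P_{n,i}\rtimes\Gamma$ be surjective, and let $\rho$ be any representation trivial on $\Gamma_1$. Then the field cut out by $\rho\circ\varphi$ meets $F_0$ in a subfield of $L_H$. So it is linearly disjoint from $K'$.

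We claim that for all $i\leq i_0$ and all $n$, there is a surjective Scholz homomorphism $\varphi:G_K\to P_{n,i}\rtimes\Gamma$ such that $\rho\circ\varphi$ is $p$-minimal for every relevant $\rho$. For $i=0$ there is nothing to prove. Assume the claim for $i-1$. The property in the claim is preserved by shrinking, because relevant representations pull back to relevant ones. So by Proposition \ref{PropLift} there is $\bar\varphi:G_K\to P_{n,i-1}\rtimes\Gamma$ with this property which has an anchored Scholz lift. We apply Theorem \ref{Twist} to the relevant representations which are non-trivial on ${\cal N}_{n,i}$. The other relevant representations factor through $\bar\varphi$. This proves the claim.

Let $\Gamma$ act on $P$ through $H$, and take an equivariant surjection $P_{n,i_0}\to P$. By the claim and Lemma \ref{LemShrink}, we can choose $\varphi$ as in the claim, for $i=i_0$, with $\varphi(D_v)\subset\Gamma$ for all $v\in\Sigma$. Let $L$ be the field cut out by
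$$G_K\longrightarrow P_{n,i_0}\rtimes\Gamma\longrightarrow P\rtimes H\longrightarrow G.$$
It is linearly disjoint from $K'$, as we saw above. The places in $\Sigma$ split completely in $L$ because they do so in $L_H$. An irreducible representation $\rho\neq1$ of $G$ either pulls back to a relevant representation, or is a non-trivial representation of $\Gal(L_H/K)$. In both cases (2) holds. This proves Theorem \ref{Main}.

\medskip

\noindent Proof of Corollary \ref{Cor1}. In (1) no $\psi$ is isomorphic to $\bar\psi$. In (2) no $\rho\neq1$ is isomorphic to $\bar\rho$. So $\epsilon(\psi,\rho)=0$ for all $\rho\neq1$, and $A(L)$ has the same rank as $A(K)$. For $z\in A(L)$, the point $\#G\cdot z-{\rm Tr}_{L/K}z$ is then a torsion point of degree at most $\#G$. There are only finitely many such torsion points, and $A(K)$ is finitely generated. So $z$ is defined over a finite extension of $K$ which does not depend on $L$. Taking $K'$ to contain it, we get $A(L)=A(K)$. For (3), take $G$ cyclic of order $n$ and a faithful character $\rho$.

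\medskip

\noindent Proof of Corollary \ref{Cor2}. Assertion (1) is immediate from the theorem. Let $\rho$ be self-dual. The local root number of $E\otimes\rho$ is $w_v(E)^{\dim\rho}$ for $v\in\Sigma$, and $(\det\rho_v)(-1)$ for $v\notin\Sigma$. The product of the latter is $1$ by reciprocity. So the global root number is $w^{\dim\rho}$, and (2) follows.

In (3), every subfield of $L$ containing $K$ is totally real, and $E$ has root number $1$ over it. The $p$-parity conjecture is a theorem for all elliptic curves over totally real fields and all $p$, by the work of T. and V. Dokchitser, Nekov\'a\v{r}, and Green and Maistret (see \cite{GM}). So the $p^\infty$-Selmer corank of $E$ is even over all these subfields. By our assumption on $G$, $m_p(\psi,\rho)$ is even for every orthogonal $\rho$ and every $p$. For the prime given by Theorem \ref{Main} it is at most $1$, hence zero.

\subsection{Examples}

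\noindent {\bf (1)} Let $K=\Q(\sqrt{-1})$ and let $E$ be the curve $y^2=x^3-x$. Then $\End_K(E)=\Z[\sqrt{-1}]$ and $E(K)$ is finite. By Corollary \ref{Cor1} (1), every finite solvable group $G\neq1$ is the Galois group of infinitely many $L/K$ with $E(L)=E(K)$. Here $G_K$ acts trivially on $E[2]$.

\medskip

\noindent {\bf (2)} Let $E$ be an elliptic curve over $\Q$ with root number $1$, of any rank. Let $G$ be $S_3$, $A_4$, $S_4$, or a non-abelian group of order $8$. These groups satisfy the condition in Corollary \ref{Cor2} (3). Choosing $K'$ as in the proof of Corollary \ref{Cor1}, we get infinitely many totally real $G$-extensions $L/\Q$ with $E(L)=E(\Q)$.

\subsection{A remark on the real constituents}\label{secremark}

The bound $\epsilon(\psi,\rho)$ cannot be replaced by zero without contradicting the parity conjecture. T. and V. Dokchitser \cite{DD} gave elliptic curves over number fields all of whose quadratic twists have root number $-1$. For such a curve and $G$ of order $2$, the parity conjecture predicts that the non-trivial character occurs in $E(L)\otimes\C$ for every $L$. Theorem \ref{Main} shows that it occurs at most once for infinitely many $L$.

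\end{document}
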